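\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{f^{\mathrm{in}}}
\newcommand{\md}{\mathrm d}
\newcommand{\ave}[1]{\left\langle #1\right\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title{Emergence and Nonlinear Stability of Mills\\ for Kinetic Equations in Swarming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

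\begin{abstract}
We study the long time behavior of the planar Vlasov equation for self-propelled particles with Rayleigh friction and pairwise interactions. Simulations have long shown that such swarms organize into rotating mills. We prove that this happens for rotation invariant data of any size. The dynamics then dissipates a free energy containing the logarithm of the angular momentum, and for confining potentials the solution approaches the set of single and double mills. A time averaged version holds for all Morse potentials. For Newtonian repulsion and harmonic attraction the density converges to an explicit annulus. We then remove the symmetry. Spectrally stable mill rings which are nondegenerate at high frequency are nonlinearly asymptotically stable, although the linearization has no spectral gap. For a class of potentials including smooth repulsive-attractive power laws, the mill ring attracts a full neighborhood of every invariant datum with positive angular momenta.
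\end{abstract}

\section{Introduction}

Schools of fish, columns of ants and colonies of bacteria are often seen circling around an empty core, although nothing marks the center of the motion. Such a pattern is called a mill. The standard minimal model for it combines self-propulsion, Rayleigh friction and a radial interaction potential $U$ \cite{LRC,DCBC}. Its mean-field limit \cite{CDP,CCR} is the equation
\begin{equation}\label{eq}
\partial_t f+v\cdot\nabla_x f-\nabla\Phi\cdot\nabla_v f+\frac1\eps\,\mathrm{div}_v\{f(1-|v|^2)v\}=0,\qquad \Phi=U\star\rho ,
\end{equation}
for a probability measure $f(t)$ on $\R^2\times\R^2$ with spatial marginal $\rho(t)$. The units are chosen so that the cruise speed is $1$.

Bostan and Carrillo \cite{BC} proved that, as $\eps\to0$ on bounded time intervals, \eqref{eq} reduces to a dynamics at fixed speed. The interest of the model, as they recall, lies in the patterns that it produces. These appear as $t\to\infty$, and this is the limit that we study. The parameter $\eps>0$ is fixed and arbitrary throughout.

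We call a measure \emph{invariant} if it is unchanged by simultaneous rotations of $x$ and $v$. A \emph{mill} is an invariant, compactly supported probability measure on whose support
\begin{equation}\label{mill}
|v|=1,\qquad x\cdot v=0,\qquad x\cdot\nabla\Phi(x)=1 .
\end{equation}
Every particle then runs on a circle and the measure is stationary. The mill is \emph{single} if all particles turn in the same sense, and \emph{double} otherwise.

Mills emerge from disordered data in simulations \cite{LRC,DCBC,CDMBC}, and their profiles have been studied in \cite{CDP,CMP}. Much less has been proved about their dynamics. The linear stability of mills supported on a circle was investigated, partly numerically, in \cite{BKSUB,ABCB}. In \cite[Section 3.3]{CKRT} they are shown to be locally stable among solutions whose agents are all rotated copies of one another, and a general stability result is described as seemingly out of reach. Kolon, Medynets and Popovici \cite{KMP} proved nonlinear stability for finitely many agents and the quadratic potential, for which the agents interact only through their center of mass. Flocks of finitely many agents are treated in \cite{CHM}. To our knowledge, neither the emergence nor the nonlinear stability of mills has been established for \eqref{eq} with a nonquadratic potential.

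We assume that $U$ is $C^2$ away from the origin and, except in Theorem \ref{T2}, that $|\nabla U|+|x||\nabla^2U|$ is bounded near the origin. We consider two behaviors at infinity:
\begin{itemize}
\item[(C)] $C^{-1}|x|^{p-1}\le \partial_rU\le C|x|^{p-1}$ for large $r=|x|$, with $p>1$;
\item[(D)] $U$ is bounded and $\nabla U\to0$ at infinity.
\end{itemize}
All the Morse potentials of \cite{DCBC} satisfy (D). An \emph{admissible} datum is a compactly supported probability measure, required to have a bounded density unless $U\in C^2(\R^2)$. We denote by $(X,V)$ the characteristics and by $W_1,W_\infty$ the usual transportation distances.

\begin{thm}\label{T1}
Let $\fin$ be admissible and invariant, with $\log|x\wedge v|\in L^1(\fin)$. Under {\rm(C)} or {\rm(D)} the solution is global, and under {\rm(C)} its support stays in a fixed compact set.

1. If the support stays bounded, in particular under {\rm(C)}, then for $\fin$-almost every characteristic
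\[
|V|\to1,\qquad X\cdot V\to0,\qquad X\cdot\nabla\Phi(t,X)\to1\qquad\text{as }t\to\infty .
\]
The $W_1$ distance from $f(t)$ to the set of mills tends to zero. In every limit mill, the mass turning counterclockwise is $\fin(\{x\wedge v>0\})$.

2. Under {\rm(D)}, with no assumption on the support, for every $L>0$
\[
\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{|x|\le L}\big(\,\big|1-|v|^2\big|+|x\cdot v|+|x\cdot\nabla\Phi-1|\,\big)\,\md f(t)\,\md t=0 .
\]
\end{thm}

The integrability condition holds for every bounded density. The theorem therefore applies to completely disordered swarms, such as positions uniform in a disc with independent velocities uniform in a disc. For Newtonian repulsion we identify the limit.

\begin{thm}\label{T2}
Let $U=\frac k2|x|^2-\kappa\log|x|$ with $k,\kappa>0$, and let $\fin$ be admissible and invariant. The solution is global, almost every characteristic satisfies $|V|\to1$ and $X\cdot V\to0$, and $\rho(t)$ converges in $W_1$ to the uniform distribution on the annulus
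\[
\{1\le k|x|^2\le1+\kappa\}.
\]
In particular $f(t)$ converges weakly to the single mill on this annulus if $x\wedge v>0$ $\fin$-a.e., and to the double mill with equal weights if $\fin$ is also symmetric under reflections.
\end{thm}

Both results come from the free energy
\begin{equation}\label{F}
\cF(f)=\int\Big(\frac{|v|^2}2-\log|x\wedge v|\Big)\md f+\frac12\int U\star\rho\;\md\rho ,
\end{equation}
which decreases along invariant solutions. For one particle in a fixed harmonic well, the corresponding Lyapunov function is used in \cite[Section 1.1]{KMP}. The functional \eqref{F} is its self-consistent version.

We turn to solutions without symmetry, for which $\cF$ need not decrease. Identify $\R^2$ with $\mathbb C$ and write
\[
U(re^{i\theta}-s)=\sum_{m\in\mathbb Z}U_m(r,s)e^{im\theta}.
\]
The coefficients are real, even in $m$ and symmetric in $(r,s)$. If $R\,\partial_rU_0(R,R)=1$, the uniform measure $f_*$ on the curve $\Gamma=\{(Re^{i\theta},ie^{i\theta})\}$ is a mill, called the \emph{mill ring}. It is \emph{spectrally stable} if each angular mode of the linearized characteristics decays, apart from rotations and translations (Definition \ref{spec}). Set $a_\infty=R^2\partial_r^2U_0(R,R)-1$. We use the following nondegeneracy condition.
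\begin{itemize}
\item[(H)] $a_\infty>-2$, $\;a_\infty U_m(R,R)>0$ for large $m$, and for every $n$, as $m\to\infty$,
\[
\|U_m(\cdot,R)\|_{C^3([R/2,3R/2])}+|\partial_r\partial_sU_m(R,R)|=O\big(m^{-n}|U_m(R,R)|^{1/2}\big).
\]
\end{itemize}
We say that $\fin$ is a \emph{$\delta$-perturbation} of a probability measure $\bar f$ if
\[
\fin=\Psi_\#(\chi\bar f),\qquad\|\Psi-\mathrm{id}\|_{C^1(\R^4)}\le\delta,\qquad\int\chi\log\chi\,\md\bar f\le\delta ,
\]
where $\chi$ is a probability density with respect to $\bar f$. No symmetry is imposed on $\Psi$ or $\chi$. Finally, $\tilde f(t)$ denotes the solution translated in $x$ so that its center of mass is at the origin.

\begin{thm}\label{T3}
Let $U\in C^\infty(\R^2)$ and let $f_*$ be a spectrally stable mill ring satisfying {\rm(H)}. For every $\eta>0$ there is $\delta>0$ with the following property. If $\bar f$ is any invariant probability measure supported within distance $\delta$ of $\Gamma$, and $\fin$ is any $\delta$-perturbation of $\bar f$, then the solution is global and
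\[
\sup_{t\ge0}W_\infty(\tilde f(t),f_*)\le\eta,\qquad\lim_{t\to\infty}W_\infty(\tilde f(t),f_*)=0 .
\]
\end{thm}

The decay rate of the $m$-th mode tends to zero faster than any power of $m$, so there is no spectral gap to exploit. The same obstacle occurs for rings of the first order aggregation equation \cite{vBM}. We control the high modes by an entropy measured along the closed curves into which the flow deforms the rotation orbits. The monotonicity of the entropy for identical Kuramoto oscillators \cite{BCM} is a one-dimensional prototype of this estimate.

Our last result verifies the hypotheses and joins the global and local theories. We write $\ave{\cdot}$ for the mean over an angle $\theta$. Consider potentials satisfying (C) and
\begin{equation}\label{class}
U(x)=\psi(|x|^2),\qquad\psi''(s)=\int_0^\infty e^{-ts}\,\nu(\md t),\qquad\Delta^2U>0 ,
\end{equation}
where $\nu\ne0$ is a finite positive measure on $(0,\infty)$ with moments of all orders.

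\begin{thm}\label{T4}
Assume {\rm(C)} and \eqref{class}. There is exactly one ring radius $R$, and every solution in Theorem \ref{T1} converges to a mill on the circle $|x|=R$. Assume moreover that
\begin{equation}\label{mean}
R^2\ave{\psi'(2R^2(1-\cos\theta))}\ge-\tfrac12 .
\end{equation}
Then $f_*$ satisfies the hypotheses of Theorem \ref{T3} for every $\eps>0$. For every invariant probability measure $\bar f$ with compact support in $\{x\wedge v>0\}$, there is $\delta>0$ such that every $\delta$-perturbation of $\bar f$ gives a global solution with $W_\infty(\tilde f(t),f_*)\to0$.
\end{thm}

For instance, all these assumptions hold for
\begin{equation}\label{ex}
U(x)=k\Big(\frac1p(1+|x|^2)^{p/2}-\frac\kappa2|x|^2\Big),\qquad 2<p<4 ,
\end{equation}
for every $k>0$ if $\kappa\le1$. In the repulsive-attractive case $\kappa>1$ they hold for small $k$, that is, for large cruise speed.

Some restriction on the data is unavoidable, since flocks are also solutions. We point out what is not proved here. Theorem \ref{T1} gives convergence to a set, and under (D) mass may escape to infinity (but see Remark \ref{Morse}). Without symmetry we treat single mill rings only, and not double or annular mills. We obtain no rate, and we do not show that the center of mass converges.

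Section \ref{S2} contains the free energy identity and the bounds on the support. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S3}. Section \ref{S4} gives an explicit criterion for spectral stability. Theorem \ref{T3} is proved in Section \ref{S5} and Theorem \ref{T4} in Section \ref{S6}. The Fourier coefficients of the potentials \eqref{class} are estimated in Appendix \ref{A}.

\section{Measure solutions}\label{S2}

\subsection{Preliminaries and the free energy}

A solution is the image of $\fin$ by the characteristic flow
\[
\dot X=V,\qquad\dot V=\frac1\eps(1-|V|^2)V-\nabla\Phi(t,X).
\]
If $\fin$ has a density, then
\begin{equation}\label{dens}
f(t,X,V)=\fin\exp\Big(\frac1\eps\int_0^t(4|V|^2-2)\,\md s\Big).
\end{equation}
For $U\in C^2(\R^2)$ there is a unique local solution, which depends continuously on the datum in $W_1$ \cite{Dob,CCR}. Our singular potentials satisfy $|\nabla^jU|\le C|x|^{-j}$ near $0$ for $j=1,2$, and local existence and uniqueness follow as for the planar Euler equation \cite[Chapter 2]{MP}. Indeed, suppose that two bounded spatial densities, supported in a fixed ball, are images of one measure by maps at uniform distance at most $d$. Then their forces, at points within distance $d$, differ by at most $Cd(1+|\log d|)$. The iteration on characteristics converges by \eqref{dens} and Osgood's lemma.

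In all cases the solution continues as long as its support in phase space is bounded. A bound $|\nabla\Phi|\le F$ along a characteristic gives
\begin{equation}\label{speed}
|V(t)|\le\max\{|V(0)|,\sqrt2,(2\eps F)^{1/3}\}.
\end{equation}

Until the end of Section \ref{S3}, the datum is admissible and invariant, and $\log|x\wedge v|\in L^1(\fin)$. By uniqueness $f(t)$ is invariant, so $\Phi(t)$ is radial. Along a characteristic we set
\[
w=|X|^2,\quad u=X\cdot V,\quad\ell=X\wedge V,\quad q=1-|V|^2,\quad g=X\cdot\nabla\Phi(t,X),\quad e=q\Big(\frac u\eps-1\Big).
\]
Since the force is central,
\begin{equation}\label{ode}
\dot w=2u,\qquad\dot u=1-g+e,\qquad\dot\ell=\frac{q\ell}\eps,\qquad u^2+\ell^2=w(1-q).
\end{equation}
In particular $\ell$ keeps its sign.

\begin{pro}\label{free}
As long as the solution exists,
\[
\cF(f(t))+\frac1\eps\int_0^t\!\!\int(1-|v|^2)^2\,\md f(s)\,\md s=\cF(\fin).
\]
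Moreover
\begin{equation}\label{lower}
\cF(f)\ge\frac12\int U\star\rho\;\md\rho-\int\log|x|\,\md\rho .
\end{equation}
\end{pro}

\begin{proof}
If $\ell\neq0$, then
\begin{equation}\label{one}
\frac{\md}{\md t}\Big(\frac{|V|^2}2-\log|\ell|\Big)=\frac{q|V|^2-q}\eps-V\cdot\nabla\Phi=-\frac{q^2}\eps-V\cdot\nabla\Phi .
\end{equation}
We integrate against $\fin$ and use $\frac{\md}{\md t}\frac12\int U\star\rho\,\md\rho=\int v\cdot\nabla\Phi\,\md f$. For singular $U$ the last identity follows by mollifying $U$, because $\rho$ is bounded. The lower bound follows from $|x\wedge v|\le|x||v|$ and $|v|^2/2\ge\log|v|$.
\end{proof}

\begin{remark}
If the force is bounded and $|v|=1$ initially, then $|q|\le C\eps$ for small $\eps$ by \cite[Section 2]{BC}. Hence $0\le\cF(\fin)-\cF(f(t))\le C\eps t$. The dissipation which forms mills needs times of order at least $1/\eps$, and it is not seen by the fixed-speed limit.
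\end{remark}

\subsection{Estimates on characteristics}

A shell in which the attraction is strong cannot be crossed, whatever the incoming speed.

\begin{lemma}\label{trap}
Let $0<d\le L$. Assume that $F_0\le\partial_r\Phi(t,r)\le F_1$ for $L\le r\le L+2d$ and $t\le T$, and that
\[
F_0>\frac{2V_*^2}d+\frac1\eps,\qquad V_*=\max\Big\{\sqrt2,\,(4\eps F_1)^{1/3},\,\frac{4\eps}d\Big\}.
\]
Then a characteristic with $|X(0)|\le L$ satisfies $|X|<L+2d$ on $[0,T]$.
\end{lemma}

\begin{proof}
Otherwise let $t_2$ be the first time at which $r=|X|$ equals $L+2d$. Let $t_0<t_1<t_2$ be the last earlier times at which it equals $L$ and $L+d$. On $[t_0,t_2]$, whenever $|V|\ge V_*$, we have $\frac{\md}{\md t}|V|\le-|V|^3/(4\eps)$. Thus $1/|V|$ grows at rate at least $1/(4\eps)$ per unit length travelled. Since a length at least $d$ is travelled in $[t_0,t_1]$, we get $|V|\le V_*$ on $[t_1,t_2]$. On this interval, whenever $\dot r\ge0$,
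\[
\ddot r=\frac{|V|^2-\dot r^2}r+\frac{q\dot r}\eps-\partial_r\Phi\le\frac{V_*^2}d+\frac1\eps-F_0<-\frac{V_*^2}d .
\]
As $\dot r(t_2)\ge0$, it follows that $\dot r\ge0$ on $[t_1,t_2]$. Multiplying by $\dot r$ and integrating gives $\dot r(t_1)^2\ge2V_*^2$, a contradiction.
\end{proof}

\begin{pro}\label{bound}
Under {\rm(C)} the solution is global and its support stays in a fixed compact set. Under {\rm(D)} it is global with bounded speeds. For the potential of Theorem \ref{T2} it is global with bounded positions.
\end{pro}

\begin{proof}
Under (D) the force is bounded and \eqref{speed} applies.

Under (C) we have $U\ge c|x|^p-C$ with $c>0$. Since $\rho$ has mean zero, Jensen's inequality gives $\iint|x-y|^p\md\rho\,\md\rho\ge\int|x|^p\md\rho$. Proposition \ref{free} therefore bounds $\int|x|^p\md\rho(t)$ uniformly in time. We split the integral defining $\partial_r\Phi$ at $|y|=r/2$, for large $r=|x|$. The inner part carries at least half of the mass and its integrand is comparable to $r^{p-1}$. The outer part is bounded by $C\int(1+|y|)^{p-1}\md\rho\le C$. Hence $\partial_r\Phi$ is comparable to $r^{p-1}$ for large $r$, uniformly in time. Lemma \ref{trap} with $d=L$ large bounds the positions, and \eqref{speed} bounds the speeds.

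For the potential of Theorem \ref{T2}, Newton's theorem gives
\begin{equation}\label{newton}
r\,\partial_r\Phi=kr^2-\kappa M(t,r),\qquad M(t,r)=\rho(t)(\{|x|\le r\}).
\end{equation}
Lemma \ref{trap} again yields a bound $|X|\le L$. It remains to bound the speeds on finite time intervals. Let $\bar V(t)$ be $2$ plus the largest speed up to time $t$. By \eqref{dens}, for $s\le t$,
\[
\frac{M(s,r)}r\le\min\Big\{\frac1r,Ar\Big\},\qquad A=C\bar V(t)^2\exp\Big(\frac4\eps\int_0^t\bar V^2\Big)\ge1 .
\]
Fix a large constant $V_0$, exceeding the initial speeds. On a time interval where $|V|\ge V_0$, friction dominates the harmonic force, so $\frac12\frac{\md}{\md t}|V|^2\le\kappa M\dot r/r$. On the same interval, $u=0$ implies $\dot u\ge|V|^2-kL^2>0$. Thus $r$ increases on at most one subinterval, and
\[
|V|^2\le V_0^2+2\kappa\int_0^L\min\{1/r,Ar\}\,\md r\le C(1+\log A).
\]
We obtain $\bar V^2\le C(1+\log\bar V+\int_0^t\bar V^2)$ and conclude by Gronwall's lemma.
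\end{proof}

\begin{remark}\label{Morse}
Lemma \ref{trap} also confines swarms under {\rm(D)}. Suppose that $\partial_rU_0(L,s)>0$ for $0\le s\le L$. By continuity, $\partial_rU_0\ge c>0$ on $[L,L+2d]\times[0,L+2d]$ for some small $d$. Consider the potential $\lambda U$ and data supported in $\{|x|\le L\}$. Until the support reaches the radius $L+2d$, we can take $F_0=c\lambda$ and $V_*^2=O(\lambda^{2/3})$. For large $\lambda$ this radius is therefore never reached. For the Morse potential $C_Re^{-|x|/l}-e^{-|x|}$, the attractive part of $\partial_rU_0(L,s)$ is positive, and the repulsive part has size at most $\frac{C_R}l\ave{e^{-L|\sin\theta|/l}}\le C_R/L$. So the condition holds for small $C_R$ and every $l$, including the values $l<C_R$ for which the core is repulsive.
\end{remark}

\section{The long time limit}\label{S3}

The dissipation only controls the speed. The other conditions in \eqref{mill} come from a kinematic fact: a bounded motion with unit speed and constant angular momentum is circular.

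\begin{lemma}\label{circle}
Let $w\in C^1(\R)$ be bounded, with $\dot w=2u$ and $u^2+\ell^2=w$ for a constant $\ell$. Then $u=0$.
\end{lemma}

\begin{proof}
Where $u\ne0$ we have $u=\pm\sqrt{w-\ell^2}$, hence $\dot u=1$. If $u$ is positive at some time, it grows linearly afterwards. If it is negative, $|u|$ grows linearly backwards in time. Both cases contradict the boundedness of $w$.
\end{proof}

\begin{lemma}\label{kin}
Consider a characteristic for which $X$ and $g$ are bounded on $\R_+$ and $q\in L^2(\R_+)$. Then $u\to0$, $wq\to0$ and $\int_t^{t+1}|e|\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We have $|u|+|\ell|\le C|V|\le C(1+|q|)$, so $\int_t^{t+1}(|e|+|\dot\ell|)\to0$. By \eqref{ode}, $u$ and $\ell$ are uniformly continuous. They are bounded, since each unit interval contains a time at which $|q|\le C$. Thus $wq=w-u^2-\ell^2$ is uniformly continuous and square integrable, and it tends to zero. For any $t_n\to\infty$, a subsequence of $(w,u,\ell)(t_n+\cdot)$ converges locally uniformly. The limit satisfies the hypotheses of Lemma \ref{circle}, so $u(t_n)\to0$ along this subsequence.
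\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Global existence and confinement are given by Proposition \ref{bound}. We have
\begin{equation}\label{g}
r\,\partial_r\Phi(t,r)=\int r\,\partial_rU_0(r,|y|)\,\md\rho(t,y).
\end{equation}
The kernel $r\partial_rU_0(r,s)$ is continuous on $[0,\infty)^2$ by dominated convergence. Under (D) it tends to zero as $s\to\infty$, uniformly for bounded $r$. As the speeds are bounded, $g$ has a modulus of continuity $\varpi$ in time while $X$ is in a given bounded set, and $\varpi$ is the same for all characteristics. Integrating the equation for $u$ gives, for $0<h\le1$,
\begin{equation}\label{barb}
|g(t)-1|\le\varpi(h)+\frac1h\Big(|u(t)|+|u(t+h)|+\int_t^{t+h}|e|\Big).
\end{equation}

1. If the support is bounded, $\cF$ is bounded below by \eqref{lower}. By Proposition \ref{free} and Fubini's theorem, $q\in L^2(\R_+)$ for almost every characteristic. Lemma \ref{kin} and \eqref{barb} give $u\to0$ and $g\to1$. Since $|g|\le C|X|$, we have $\liminf w>0$, and therefore $q\to0$.

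Let $f_\infty$ be the limit of $f(t_n)$ for some $t_n\to\infty$. By \eqref{g}, $x\cdot\nabla\Phi(t_n)$ converges locally uniformly to the same quantity computed from $f_\infty$. Dominated convergence shows that \eqref{mill} holds $f_\infty$-a.e., hence on its support. On this support $|x\wedge v|=|x|>0$, so the conserved mass of $\{x\wedge v>0\}$ passes to the limit. The convergence to the set of mills follows by compactness.

2. Now $|X|\le C(1+t)$, and Proposition \ref{free} gives $\int_0^T\!\int q^2\,\md\fin\md t\le C\log(2+T)$. Denote by $[\,\cdot\,]_T$ the average over $t\in[0,T]$ and over the characteristics. Then $[\,|q|\,]_T\to0$. Set
\[
\hat u=\frac u{\sqrt{1+w}},\qquad H=\frac{w-\ell^2}{1+w}=\hat u^2+O(|q|).
\]
Both are bounded, $\hat u$ has a bounded derivative, and
\[
\dot H=\frac{2u(1+\ell^2)}{(1+w)^2}+O(|q|).
\]
For $0<\eta<1$ let $\sigma(s)=\max\{-1,\min\{1,s/\eta\}\}$. Then $s\sigma(s)\ge(|s|-\eta)_+$, and $|H|\le\eta^2+C|q|$ wherever $|\hat u|\le\eta$. Consequently
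\[
\frac{\md}{\md t}\big(\sigma(\hat u)H\big)\ge\frac{2|u|}{(1+w)^2}-C\eta-\frac C\eta|q| .
\]
We average, let $T\to\infty$ and then $\eta\to0$. This gives $[\,|u|\mathbf 1_{|X|\le L}]_T\to0$ for every $L$. Finally we multiply \eqref{barb} by $\mathbf 1_{|X(t)|\le L}$ and average. We obtain $\limsup_T[\,|g-1|\mathbf 1_{|X|\le L}]_T\le\varpi(h)$, and $h$ is arbitrary.
\end{proof}

For Newtonian repulsion the kernel in \eqref{g} is discontinuous, and we have to show that mass does not concentrate on circles.

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{bound} and \eqref{newton}, $X$ and $g$ are bounded and $\cF$ is bounded below. So Lemma \ref{kin} applies to almost every characteristic. With $M=M(t,|X|)$ we have
\begin{equation}\label{ww}
\tfrac12\ddot w=1-kw+\kappa M+e ,\qquad\dot w\to0 .
\end{equation}
Integrating over $[t,t+1]$ yields
\begin{equation}\label{avg}
kw(t)-1-\kappa\int_t^{t+1}M\,\md s\to0 .
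\end{equation}
Hence $\liminf kw\ge1$ and $q\to0$.

Let $\rho(t_n)\to\rho_\infty$ with $t_n\to\infty$. We claim that $\rho_\infty$ charges no circle. Consider a second characteristic, marked by a prime. As $M(t,\cdot)$ is nondecreasing, \eqref{ww} gives, in the sense of distributions,
\[
\frac12\frac{\md^2}{\md t^2}|w-w'|\ge\kappa|M-M'|-k|w-w'|-|e|-|e'| .
\]
Take $0\le\varphi\in C_c^\infty(0,1)$ with integral $1$. For almost every pair we obtain
\begin{equation}\label{pair}
\int\varphi(t-t_n)|M-M'|\,\md t\le C|w-w'|(t_n)+o(1).
\end{equation}
The constant does not depend on the pair, and the $o(1)$ may be taken at most $1$. Since $\rho(t)$ has a density, at each time $M$ is uniformly distributed on $[0,1]$ under $\fin$. Thus $\iint_{A\times A}|M-M'|\,\md\fin\md\fin\ge\fin(A)^3/4$ for every set $A$ of characteristics.

Suppose that the circle $|x|^2=w_0$ has mass $m_0>0$ for $\rho_\infty$. For $\eta>0$ and large $n$, the set $A_n=\{|w(t_n)-w_0|<\eta\}$ has mass at least $m_0/2$. Integrating \eqref{pair} over $A_n\times A_n$ and using dominated convergence gives $m_0^3\le C\eta$. This is false for small $\eta$, which proves the claim.

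The mass function $M_\infty$ of $\rho_\infty$ is therefore continuous. Since $\dot w\to0$, we have $\rho(t_n')\to\rho_\infty$ for any $t_n'\in[t_n,t_n+1]$. Hence $M(t,r)\to M_\infty(r)$ uniformly in $r$ and in $t\in[t_n,t_n+1]$. Then \eqref{avg} gives $k|x|^2=1+\kappa M_\infty(|x|)$ for $\rho_\infty$-a.e.\ $x$. But $M_\infty(|x|)$ is uniform on $[0,1]$ under $\rho_\infty$, so $k|x|^2$ is uniform on $[1,1+\kappa]$. This identifies $\rho_\infty$. The last assertions follow because the sign of $\ell$ and the reflection symmetry are preserved.
\end{proof}

\section{The linear problem}\label{S4}

From now on $U$ is smooth. Dividing $x$, $t$ and $\eps$ by $R$, and replacing $U$ by $U(R\,\cdot)$, we may assume that $R=1$. We set $\gamma=2/\eps$ and $\Phi_*=U_0(\cdot,1)$, so that $\Phi_*'(1)=1$ and $\Phi_*''(1)=1+a_\infty$.

In the ring, the particle with label $\alpha$ has polar angle $\alpha+t$. Displace it by $e^{im\alpha}\xi_1(t)$ in the radial direction and by $e^{im\alpha}\xi_2(t)$ in the tangential direction. Its velocity changes by $e^{im\alpha}(\dot\xi_1-\xi_2,\dot\xi_2+\xi_1)$. The potential at radius $r$ and angle $\alpha+t$ changes by $e^{im\alpha}(\partial_sU_m(r,1)\xi_1-imU_m(r,1)\xi_2)$. The linearized characteristics are therefore
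\begin{equation}\label{lin}
\begin{aligned}
&\ddot\xi_1-2\dot\xi_2+a_m\xi_1-ic_m\xi_2=0,\\
&\ddot\xi_2+2\dot\xi_1+ic_m\xi_1+b_m\xi_2+\gamma(\dot\xi_2+\xi_1)=0,
\end{aligned}
\end{equation}
where, at $(r,s)=(1,1)$,
\[
a_m=a_\infty+\partial_r\partial_sU_m,\qquad b_m=m^2U_m,\qquad c_m=m\,\partial_rU_m .
\]
The eigenvalues are the numbers $-i\omega$, where $\omega$ is a root of $P_m+i\gamma Q_m$ with
\[
P_m=(a_m-\omega^2)(b_m-\omega^2)-(2\omega-c_m)^2,\qquad Q_m=\omega^3-(a_m+2)\omega+c_m .
\]
Rotations give the root $\omega=0$ for $m=0$. Translations give the solution $\xi=(1,i)e^{it}$ for $m=1$. Hence $\omega=-1$ is a root for $m=1$, and $a_1=b_1=-1-c_1$. Negative $m$ are obtained by complex conjugation.

\begin{defi}\label{spec}
The ring is spectrally stable if, after removing one factor $\omega$ for $m=0$ and one factor $\omega+1$ for $m=1$, all roots of $P_m+i\gamma Q_m$ have negative imaginary part for all $m\ge0$.
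\end{defi}

\begin{pro}\label{crit}
Spectral stability does not depend on $\eps$. It holds whenever
\[
a_0>-2,\qquad|b_1|<1,\qquad c_m^2<4\min\{a_m,b_m\}\quad\text{for }m\ge2 .
\]
\end{pro}

\begin{proof}
Let $P,Q$ be the real monic polynomials left after removing the indicated factors. A real root of $P+i\gamma Q$ is a common root of $P$ and $Q$, hence a root for every $\gamma$. The first assertion follows by continuity of the roots in $\gamma>0$.

For the second we use the Hermite--Biehler argument. Suppose that $Q$ has only simple real roots $\omega_j$ and that $P(\omega_j)Q'(\omega_j)<0$. Then $P/Q=\omega+\beta_0-\sum_j\beta_j/(\omega-\omega_j)$ with $\beta_0$ real and $\beta_j>0$. Its imaginary part has the sign of $\mathrm{Im}\,\omega$, so $P/Q=-i\gamma$ forces $\mathrm{Im}\,\omega<0$. We check this condition in each case.

For $m=0$ we have $Q=\omega^2-(a_0+2)$, and $P=-2\omega$ at its roots.

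For $m=1$ put $c=1+b_1\in(0,2)$. Then $Q=\omega^2-\omega-c$ and $P=(\omega+1)((\omega-1)^2-2c)$. The roots of $Q$ lie in $(-1,0)$ and $(1,2)$, and there $P=-(\omega+1)^2(\omega-1)$.

For $m\ge2$ we have $Q(-\sqrt{a_m})>0>Q(\sqrt{a_m})$. So $Q$ has three real roots, separated by $\pm\sqrt{a_m}$, at which $Q'$ has the signs $+,-,+$. At such a root $2\omega-c_m=\omega(\omega^2-a_m)$, whence
\[
P=(a_m-\omega^2)(\omega^2-c_m\omega+b_m).
\]
The last factor is positive, so $P$ has the signs $-,+,-$.
\end{proof}

\section{The nonlinear problem}\label{S5}

In this section we assume the hypotheses of Theorem \ref{T3}. We work with $\tilde f$ and drop the tilde.

\subsection{Coordinates adapted to the ring}

The position equation is now $\dot x=v-\int v'\,\md f$. Since $\int x'\,\md f=0$ and $\int(x'+v')\,\md f_*=0$, the characteristics $z=(x,v)$ satisfy
\begin{equation}\label{mf}
\dot z=B(z)+E(t,z),\qquad E(t,z)=\int K(z,z')\,\md(f(t)-f_*)(z'),
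\end{equation}
with
\[
B(z)=\Big(v,\frac1\eps(1-|v|^2)v-\nabla\Phi_*(x)\Big),\qquad K(z,z')=-\big(x'+v',\nabla U(x-x')\big).
\]
The term $x'$ has no effect on our solution. Its role is to damp the translation mode of the linearization.

Near $\Gamma$ write $x=(1+y_1)e^{i\phi}$ and $v=(y_2+i(1+y_3))e^{i\phi}$, with $|y|\le1/2$. To first order in $y$, the flow of $B$ is
\[
\dot\phi=1+y_3-y_1,\qquad\dot y=\Lambda y:=\big(y_2,\;2y_3-(a_\infty+2)y_1,\;-y_2-\gamma y_3\big).
\]
The characteristic polynomial of $\Lambda$ is $\lambda^3+\gamma\lambda^2+(a_\infty+4)\lambda+\gamma(a_\infty+2)$. Since $a_\infty>-2$, the matrix $\Lambda$ is Hurwitz, that is, its eigenvalues have negative real parts. We replace $\phi$ by
\[
\theta=\phi+l\cdot y,\qquad l_2=-\frac1{a_\infty+2},\qquad l_1=l_3=\frac{a_\infty}{\gamma(a_\infty+2)},
\]
where $l$ is chosen so that $l\cdot\Lambda y=y_1-y_3$. From now on all vector fields are expressed in the coordinates $(\theta,y)$, with components marked by superscripts. Rotations act by shifting $\theta\in\T$, and $f_*=\md\theta\otimes\delta_{y=0}$ with $\md\theta$ normalized. By rotation symmetry,
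\[
B=(\Omega(y),G(y)),\qquad\Omega(y)=1+O(|y|^2),\qquad G(y)=\Lambda y+O(|y|^2),
\]
and $K$ is a smooth function $K(\theta-\theta',y,y')$. Let $K_m(y)$ and $K_m'(y)$ be the Fourier coefficients of $K(\cdot,y,0)$ and $\partial_{y'}K(\cdot,y,0)$.

\begin{lemma}\label{high}
For large $|m|$ we have $d_m:=\mathrm{Re}(imK_m^\theta(0))>0$. Moreover, as $N\to\infty$,
\[
\tau_N:=\Big(\sum_{|m|>N}\frac{m^4\|K_m\|_{C^2}^2+m^2|K_m'(0)|^2}{d_m}\Big)^{1/2}+\sum_{|m|>N}m^2\|K_m'\|_{C^2}\to0 .
\]
\end{lemma}

\begin{proof}
The term $x'+v'$ only contributes to $m=\pm1$. A force with polar components $(F_r,F_\phi)$ has $\theta$-component $l_2F_r+l_3F_\phi$ and $y$-component $(0,F_r,F_\phi)$. For the force $-\nabla U(x-x')$, the $m$-th Fourier coefficient of $(F_r,F_\phi)$ in $\theta-\theta'$ is
\[
-e^{-im\,l\cdot(y-y')}\Big(\partial_rU_m(r,s),\frac{im}rU_m(r,s)\Big),\qquad r=1+y_1,\quad s=1+y_1' .
\]
Thus $d_m=l_3m^2U_m(1,1)$ for $|m|\ge2$, which is positive for large $|m|$ by (H). The same formula, the symmetry of $U_m$ and (H) show that $\|K_m\|_{C^2}+|K_m'(0)|=O(|m|^{-n}d_m^{1/2})$ for every $n$. The second series converges because $K$ is smooth.
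\end{proof}

\begin{lemma}\label{low}
For $m\ne0$, the linear map
\[
L_m(\vartheta,y)=(0,\Lambda y)-imK_m(0)\vartheta+K_m'(0)y
\]
on $\mathbb C\times\mathbb C^3$ is Hurwitz. So is the map $y\mapsto\Lambda y+(K_0'(0)y)^y$ on $\mathbb C^3$.
\end{lemma}

\begin{proof}
The map $L_m$ is the linearization of \eqref{mf} for characteristics of the form $(\alpha+t,0)+e^{im\alpha}(\vartheta,y)$. Without the term $x'+v'$, this is the system \eqref{lin} written in other coordinates. This settles $|m|\ge2$. For $m=0$, the second map of the statement is the quotient of $L_0$ by the rotation mode $(1,0)$.

For $m=1$, the term $x'+v'$ adds to $\dot x$ a vector independent of $\alpha$. It is thus a linear map whose range is the translation mode, and it acts on that mode as multiplication by $-1$. It changes the eigenvalue $i$ into $i-1$ and leaves the other three unchanged. The case $m=-1$ is conjugate.
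\end{proof}

\subsection{The entropy along curves}

Being invariant, $\bar f$ has the form $\md\alpha\otimes\bar\nu(\md\zeta)$ in the coordinates $(\theta,y)=(\alpha,\zeta)$. Let $(\Theta,Y)(t,\alpha,\zeta)$ be the centered characteristic issued from $\Psi(\alpha,\zeta)$. Then $f(t)$ is the image of $\chi\bar f$ by $(\Theta,Y)(t)$. For each $\zeta$, the map $\alpha\mapsto(\Theta,Y)$ describes a closed curve. We introduce its stretching, its slope, and an entropy:
\[
J=\partial_\alpha\Theta,\qquad\Pi=\frac{\partial_\alpha Y}J,\qquad S(t)=\int\chi\log\frac\chi J\,\md\bar f .
\]
Differentiating \eqref{mf} in $\alpha$ gives
\begin{equation}\label{JP}
\begin{aligned}
\dot J&=\beta J,\qquad\beta=\partial_\theta E^\theta+(\nabla\Omega+\nabla_yE^\theta)\cdot\Pi,\\
\dot\Pi&=\partial_\theta E^y+(\nabla G+\nabla_yE^y)\Pi-\beta\Pi .
\end{aligned}
\end{equation}
For small $\delta$, $J(0)$ is close to $1$. As long as $Y$ stays in the coordinate domain and $\Pi$ stays bounded, $J$ remains positive and $\Theta(t,\cdot,\zeta)$ is a diffeomorphism of $\T$. Hence $J\bar f$ is a probability measure under which $\Theta$ is uniform. By Pinsker's inequality, every bounded function $\varphi$ on $\T$ satisfies
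\begin{equation}\label{pinsker}
\Big|\int\varphi(\theta)\,\md f(t)-\int\varphi\,\md\theta\Big|=\Big|\int\varphi(\Theta)(\chi-J)\,\md\bar f\Big|\le\sqrt{2S}\,\|\varphi\|_\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Set
\[
\cY(t)=\sup_{\mathrm{supp}\,\bar f}(|Y|+|\Pi|),\qquad\cE(t)=\|E(t)\|_{C^2(\T\times\{|y|\le1/2\})},\qquad\cN=\cY+\cE .
\]
The initial center of mass is $O(\sqrt\delta)$. So $\delta_0:=\cY(0)+\sqrt{S(0)}$ tends to zero with $\delta$, uniformly in $\bar f$, $\Psi$ and $\chi$. Let $\eta_0$ be small, and consider an interval $[0,T]$ on which
\begin{equation}\label{boot}
\cY+\sqrt S\le\eta_0 .
\end{equation}
We write $\|\cdot\|$ for the norm of $L^2(0,T)$. We take $N$ so large that $d_m>0$ for $|m|>N$ and $\tau_N\le1$. The constants below are independent of $T$, $\delta$ and $\eta_0$, and only those written $C_N$ depend on $N$.

\emph{Step 1: transverse contraction.} By \eqref{mf} and \eqref{JP}, both $\dot Y-\Lambda Y$ and $\dot\Pi-\Lambda\Pi$ are $O(\eta_0\cY+\cE)$. Hence, for some $\lambda>0$,
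\begin{equation}\label{duh}
\cY(t)\le Ce^{-\lambda t}\delta_0+C\int_0^te^{-\lambda(t-s)}(\eta_0\cY+\cE)\,\md s .
\end{equation}
For small $\eta_0$, Young's inequality gives
\begin{equation}\label{e1}
\sup_{[0,T]}\cY+\|\cN\|\le C(\delta_0+\|\cE\|).
\end{equation}

\emph{Step 2: the field.} Define the moments
\[
\mu_m=\int e^{-im\theta}\,\md(f-f_*),\qquad\mu_m'=\int ye^{-im\theta}\,\md f .
\]
Then $\mu_0=0$ and $|\mu_m'|\le\cY$. A Taylor expansion of $K$ in $y'$ gives
\begin{equation}\label{expand}
E(t,\theta,y)=\sum_me^{im\theta}\big(K_m(y)\mu_m+K_m'(y)\mu_m'\big)+O(\cY^2),
\end{equation}
where the remainder is measured in $C^2$. Put
\[
\cZ=\sum_{|m|\le N}(|\mu_m|+|\mu_m'|),\qquad\cD=\sum_{|m|>N}d_m|\mu_m|^2 .
\]
The Cauchy--Schwarz inequality and the definition of $\tau_N$ yield
\begin{equation}\label{e2}
\cE\le C_N\cZ+C\tau_N(\sqrt\cD+\cY)+C\eta_0\cY .
\end{equation}

\emph{Step 3: low modes.} For $|m|\le N$ we have
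\begin{align*}
\dot\mu_m&=-im\int e^{-im\theta}(\Omega+E^\theta)\,\md f,\\
\dot\mu_m'&=\int e^{-im\theta}\big(G+E^y-im(\Omega+E^\theta)y\big)\md f .
\end{align*}
We replace $\Omega$ by $1$, $G$ by $\Lambda y$ and $E(t,\theta,y)$ by $E(t,\theta,0)$, and we drop $E^\theta y$. The error is at most $C_N(\cY^2+\cY\cE)$. In the remaining integrals of $E$ we replace $\md f$ by $\md\theta$. By \eqref{pinsker} this costs at most $C_N\sqrt S\,\cE$. We then insert \eqref{expand}. For $m\ne0$, the vector $Z_m=(i\mu_m/m,\mu_m')$ satisfies
\[
\big|\dot Z_m-(L_m-im)Z_m\big|\le C_N\eta_0\,\cN .
\]
The same holds for $\mu_0'$ with the second map of Lemma \ref{low}. All these matrices are Hurwitz, and $\cZ(0)\le C_N\delta_0$ by \eqref{pinsker}. Therefore
\begin{equation}\label{e3}
\|\cZ\|\le C_N(\delta_0+\eta_0\|\cN\|).
\end{equation}

\emph{Step 4: high modes.} Since $\nabla\Omega(0)=0$, we have $\beta=\partial_\theta E^\theta(t,\Theta,0)+O(\cN^2)$. This is the purpose of the choice of $\theta$. Using \eqref{expand}, we find
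\[
\dot S=-\int\beta\chi\,\md\bar f=-\mathrm{Re}\sum_{m\ne0}im\big(K_m(0)\mu_m+K_m'(0)\mu_m'\big)^\theta\,\overline{\mu_m}+O(\cN^2).
\]
The terms with $|m|\le N$ are bounded by $C_N\cZ^2$. Those with $|m|>N$ contribute at most $-\cD+\tau_N\cY\sqrt\cD$. Thus $\dot S+\frac12\cD\le C_N\cZ^2+C\cN^2$. Since $S\ge0$,
\begin{equation}\label{e4}
\sup_{[0,T]}\sqrt S+\|\sqrt\cD\|\le C\delta_0+C_N\|\cZ\|+C\|\cN\| .
\end{equation}

\emph{Step 5: conclusion.} Combining \eqref{e1}, \eqref{e2}, \eqref{e3} and \eqref{e4}, we get
\[
\|\cN\|\le C_N\delta_0+(C\tau_N+C_N\eta_0)\|\cN\| .
\]
We first fix $N$ with $C\tau_N\le1/4$, and then $\eta_0$ with $C_N\eta_0\le1/4$. It follows that
\begin{equation}\label{final}
\sup_{[0,T]}(\cY+\sqrt S)+\|\cN\|+\|\cZ\|+\|\sqrt\cD\|\le C_N\delta_0 .
\end{equation}
For small $\delta$ this improves \eqref{boot}. By continuity the solution is global and \eqref{final} holds with $T=\infty$.

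Since $\cN\in L^2(\R_+)$, \eqref{duh} gives $\cY\to0$. Each $\mu_m$ belongs to $L^2(\R_+)$ and has a bounded derivative, so it tends to zero. The $\theta$-marginal of $f(t)$ thus converges weakly to $\md\theta$. Let $\varrho(t)$ be the uniform distance between their distribution functions on $[0,2\pi)$. Then $\varrho\to0$, and $\varrho\le\sqrt{2S}$ by \eqref{pinsker}. The monotone coupling of the angles gives $W_\infty(f(t),f_*)\le C(\cY+\varrho)$, which proves both assertions.
\end{proof}

\section{Large data without symmetry}\label{S6}

We now assume (C) and \eqref{class}.

\begin{lemma}\label{uniq}
There is exactly one ring radius $R$, and every mill is supported on $|x|=R$. Moreover $a_\infty>0$, and $\Phi_*(r)-\log r$ attains its minimum only at $r=R$.
\end{lemma}

\begin{proof}
Let $\rho$ be a radial, compactly supported probability measure. Since $\Delta^2\Phi>0$, the radial function $\Delta\Phi$ is strictly increasing. Now $2\Phi'(r)/r$ is its average over the disc of radius $r$, so $(\Phi'/r)'>0$. In particular the equation $\Phi'/r=r^{-2}$ has at most one solution. Every mill is therefore supported on one circle, and $a_\infty=R^3(\Phi_*'/r)'(R)>0$. The function $\Phi_*-\log r$ decreases for $r<R$ and increases for $r>R$. The radius solves
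\[
2R^2\ave{\psi'(2R^2(1-\cos\theta))(1-\cos\theta)}=1 .
\]
The mean in this formula increases with $R$, and it is eventually positive by (C). So there is exactly one solution.
\end{proof}

To apply Theorem \ref{T3} we need the whole support to approach the ring, and not only almost every particle.

\begin{pro}\label{unif}
Let $\bar f(t)$ be the solution with an invariant datum compactly supported in $\{x\wedge v>0\}$. Then $\sup\{\mathrm{dist}(z,\Gamma):z\in\mathrm{supp}\,\bar f(t)\}\to0$.
\end{pro}

\begin{proof}
By Theorem \ref{T1} and Lemma \ref{uniq}, the support stays bounded and $\bar f(t)\to f_*$. Hence $\nabla\Phi(t)\to\nabla\Phi_*$ locally uniformly. On $\{x\wedge v>0\}$ define
\[
\cH=\frac{|v|^2}2-\log(x\wedge v)+\Phi_*(|x|)-\Big(\frac12+\Phi_*(R)-\log R\Big).
\]
By Lemma \ref{uniq}, $\cH\ge0$ with equality only on $\Gamma$. Within a bounded set, its sublevel sets are compact and shrink to $\Gamma$. By \eqref{one}, uniformly over the characteristics issued from the support,
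\begin{equation}\label{Hdot}
\dot\cH=-q^2/\eps+o(1)\qquad\text{as }t\to\infty .
\end{equation}

Fix $\eta>0$. We claim that there is an integer $n$ such that, for all these characteristics,
\[
t\ge n,\quad\cH(t)\ge\eta\quad\Longrightarrow\quad\int_{t-n}^{t+n}q^2\ge\frac1n .
\]
Otherwise a sequence of time shifted characteristics converges to a bounded entire trajectory in the field $\Phi_*$, with $q=0$ and $\ell\ge0$, which is not on $\Gamma$ at time $0$. By Lemma \ref{circle} it satisfies $u=0$, and then $g=1$ by \eqref{ode}. So it lies on $\Gamma$, a contradiction.

Let $\cH^*(t)$ be the maximum of $\cH$ on the support at time $t$. It is locally bounded in time. Distinguishing the cases $\cH(t)<\eta$ and $\cH(t)\ge\eta$ in \eqref{Hdot}, we get for large $t$
\[
\cH^*(t+n)\le\max\Big\{2\eta,\;\cH^*(t-n)-\frac1{2n\eps}\Big\}.
\]
Iterating gives $\limsup\cH^*\le2\eta$, and $\eta$ is arbitrary.
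\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The first assertion follows from Theorem \ref{T1} and Lemma \ref{uniq}, since a mill on a given circle is determined by its counterclockwise mass. The hypotheses of Theorem \ref{T3} are verified in Proposition \ref{verif} below. Let $\delta_1$ be given by that theorem for $\eta=1$. By Proposition \ref{unif}, there is $T$ such that the invariant measure $\bar f(T)$ is supported within distance $\delta_1$ of $\Gamma$.

Let $\fin=\Psi_\#(\chi\bar f)$ be a $\delta$-perturbation of $\bar f$, so that $W_1(\fin,\bar f)\le C\sqrt\delta$. Denote by $Z_t$ and $\bar Z_t$ the two characteristic flows. We cut off the potential and the friction outside a large ball. Dobrushin's estimate \cite{Dob} then gives $W_1(f(t),\bar f(t))\le C_T\sqrt\delta$ on $[0,T]$. As $U$ is smooth, the forces differ by $O(\sqrt\delta)$ in $C^1$. So do the flows, on a fixed neighborhood of the support of $\bar f$. For small $\delta$ the cutoff is therefore inactive. Now
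\[
f(T)=(Z_T\circ\Psi\circ\bar Z_T^{-1})_\#\big((\chi\circ\bar Z_T^{-1})\,\bar f(T)\big).
\]
The density in this formula has the same entropy as $\chi$. The map is $O(\sqrt\delta)$ close to the identity in $C^1$ on a fixed neighborhood of the support of $\bar f(T)$, and it extends to $\R^4$ with a bound of the same order. For small $\delta$, $f(T)$ is thus a $\delta_1$-perturbation of $\bar f(T)$, and Theorem \ref{T3} applies from time $T$.
\end{proof}

\appendix
\section{Fourier coefficients of the potential}\label{A}

\begin{pro}\label{verif}
Under {\rm(C)}, \eqref{class} and \eqref{mean}, the ring satisfies {\rm(H)} and the conditions of Proposition \ref{crit}.
\end{pro}

\begin{proof}
The assumptions are preserved by scaling, so we take $R=1$. We know that $a_\infty>0$. We use the modified Bessel functions, which satisfy
\[
e^{2z\cos\theta}=\sum_mI_m(2z)e^{im\theta},\qquad I_m(2z)=\sum_{j\ge0}\frac{z^{m+2j}}{j!\,(m+j)!}\quad(m\ge0).
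\]
For $z>0$, the numbers $I_m(2z)$ are positive and decreasing in $m\ge0$. Up to an affine function, $\psi(s)$ equals $\int t^{-2}(e^{-ts}-1+ts)\,\nu(\md t)$. Hence, for $m\ge2$,
\begin{equation}\label{bessel}
U_m(r,s)=\int t^{-2}e^{-t(r^2+s^2)}I_m(2trs)\,\nu(\md t).
\end{equation}
Thus $u_m:=U_m(1,1)$ is positive and decreasing for $m\ge2$. The power series shows that the integrand in \eqref{bessel}, and hence $U_m$, is a positive semidefinite kernel in $(r,s)$. The Cauchy--Schwarz inequality for such kernels gives
\begin{equation}\label{cs}
|\partial_r^jU_m(r,1)|^2\le u_m\,(\partial_r^j\partial_s^jU_m)(r,r).
\end{equation}

\emph{Condition {\rm(H)}.} The last factor in \eqref{cs} is a Fourier coefficient of a smooth function. It decays faster than any power of $m$, locally uniformly in $r$, which gives the bound on $U_m(\cdot,1)$. By Bessel's equation, at $r=s=1$,
\[
0\le\partial_r\partial_s\big(e^{-t(r^2+s^2)}I_m(2trs)\big)=e^{-2t}\big((8t^2+m^2)I_m(2t)-8t^2I_m'(2t)\big).
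\]
We drop the last term and use the Cauchy--Schwarz inequality with respect to $\nu$:
\[
0\le\partial_r\partial_sU_m(1,1)\le m^2u_m+8u_m^{1/2}\Big(\int t^2e^{-2t}I_m(2t)\,\nu(\md t)\Big)^{1/2}.
\]
The last integral is the $m$-th Fourier coefficient of $\psi^{(4)}(2-2\cos\theta)$. Like $u_m$, it decays faster than any power. This proves (H).

\emph{Spectral stability.} Below, $\psi'$ and $\psi''$ are evaluated at $2-2\cos\theta$. For $n\ge1$ let
\[
h_n=-\ave{\psi'\cos n\theta}=\int t^{-1}e^{-2t}I_n(2t)\,\nu(\md t).
\]
This sequence is positive and decreasing. The equation for the radius reads $\ave{\psi'}+h_1=\frac12$, so \eqref{mean} means that $h_1\le1$. Direct differentiation, with an integration by parts for $b_m$, gives
\begin{gather*}
a_0=a_\infty+2h_1+4\ave{\psi''(1-\cos\theta)^2}>0,\qquad b_1=-\tfrac12+h_1-h_2\in(-\tfrac12,\tfrac12),\\
b_m=m(h_{m-1}-h_{m+1}),\qquad c_m=m(h_{m-1}-2h_m+h_{m+1})\qquad(m\ge2).
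\end{gather*}
Let $m\ge2$. The monotonicity of $(h_n)$ gives $|c_m|\le b_m$. By \eqref{cs} we have $a_m\ge a_\infty>0$ and $c_m^2\le a_mb_m$. So $c_m^2\le b_m\min\{a_m,b_m\}$, and it suffices to show that $b_m<4$. Since $(u_n)$ decreases and $nu_n=h_{n-1}-h_{n+1}$,
\[
\frac{b_m}2=\frac{m^2}2u_m\le\sum_{n=2}^mnu_n<h_1+h_2<2 .\qedhere
\]
\end{proof}

We finish with the example \eqref{ex}. There $\psi''$ is a positive multiple of $(1+s)^{-j}$, with $j=2-p/2\in(0,1)$. So $\nu$ is a multiple of $t^{j-1}e^{-t}\,\md t$. Moreover $\Delta^2U=16(s^2\psi'')''$ at $s=|x|^2$, and
\[
\big(s^2(1+s)^{-j}\big)''=(1+s)^{-j-2}\big(2+4(1-j)s+(1-j)(2-j)s^2\big)>0 .
\]
If $\kappa\le1$, then $\psi'\ge0$ and \eqref{mean} holds. If $\kappa>1$, the equation for the radius forces $R\to\infty$ as $k\to0$. The mean in \eqref{mean} is then positive for small $k$.

\end{document}
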